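\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title[Weak-type of discrete oscillatory integrals]{The weak-type $(1,1)$ of discrete oscillatory singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a singular integral on $\Z^n$ with a polynomial phase is of weak-type $(1,1)$, as is its maximal truncation, with bounds independent of the coefficients of the phase. We factor the operator into an $\ell^1$-bounded operator and a Calder\'on--Zygmund operator. The $\ell^p$ bound for the second factor contains the discrete polynomial Carleson theorem, which we also prove. As a consequence, polynomially modulated ergodic Hilbert transforms converge almost everywhere for $L^1$ functions.
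\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the endpoint behaviour of oscillatory singular integrals on the lattice $\Z^n$. Write $e(\theta):=e^{2\pi i\theta}$ and $|h|:=\max_i|h_i|$, and let $\PP$ be the space of real polynomials in $n$ variables of degree at most $D$. A \emph{Calder\'on--Zygmund kernel} is a function $K$ on $\Z^n\setminus\{0\}$ such that
\begin{equation}\label{cz}
|K(h)|\le |h|^{-n},\qquad |K(h)-K(h')|\le |h|^{-n-1},\qquad \Big|\sum_{0<|h|\le N}K(h)\Big|\le 1
\end{equation}
for all non-zero $h,h'$ with $|h-h'|=1$ and all $N$. Given such a kernel and a real phase $P(x,y)$, we set
\[
T_Nf(x):=\sum_{0<|x-y|\le N} e(P(x,y))K(x-y)f(y),\qquad T_*f:=\sup_{N\ge1}|T_Nf|.
\]
The example to keep in mind has $n=1$ and a polynomial $P$ in one variable:
\begin{equation}\label{model}
T_Nf(x)=\sum_{0<|h|\le N}\frac{e(P(h))}{h}f(x-h).
\end{equation}

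On $\R^n$ the theory for polynomial phases is complete. The $L^p$ bounds are due to Ricci and Stein \cite{rs}, the weak-type $(1,1)$ to Chanillo and Christ \cite{cc}, and the weak-type $(1,1)$ of the maximal truncation to Krause and Lacey \cite{kl}.

On the lattice, the $\ell^2$ theory goes back to Arkhipov and Oskolkov \cite{ao} and to Stein and Wainger \cite{sw}. For phases of the form $P(x-y)$, the bounds for $T_*$ on $\ell^p$, $1<p<\infty$, follow from the theory of discrete Radon transforms \cite{iw}, \cite{mst}. Kesler and Mena \cite{km} obtained sparse bounds, with exponents larger than $1$, for \eqref{model} with $P(h)=\alpha h^2$. To our knowledge the endpoint $p=1$ has remained open, already for \eqref{model} with $P(h)=\alpha h^3$. Our main result settles it.

\begin{theorem}\label{main}
Let $K$ obey \eqref{cz}, and suppose that $P(\cdot,y)\in\PP$ for each $y\in\Z^n$. Then
\[
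|\{x\in\Z^n: T_*f(x)>\alpha\}|\le C_{n,D}\,\alpha^{-1}\|f\|_1
\]
for all $f\in\ell^1(\Z^n)$ and $\alpha>0$.
\end{theorem}

Nothing is assumed about the way in which $P$ depends on $y$. The proof yields a second result along the way.

\begin{theorem}\label{carleson}
Let $K$ obey \eqref{cz} and let $1<p<\infty$. Then
\[
\Big\|\sup_{P\in\PP}\sup_{N\ge1}\Big|\sum_{0<|h|\le N}e(P(h))K(h)f(\cdot-h)\Big|\,\Big\|_p\le C_{n,D,p}\|f\|_p .
\]
\end{theorem}

This is the lattice version of the polynomial Carleson theorem of Lie \cite{lie} and Zorin-Kranich \cite{zk}. For $D=1$ it follows by transference from the classical theory \cite{carl}, \cite{hunt}, \cite{sj}. For polynomials without linear terms it is due to Krause \cite{krause}, after work of Krause and Roos \cite{kr}. We know of no earlier proof of the unrestricted statement.

\begin{corollary}\label{ergodic}
Let $(\tau^h)_{h\in\Z^n}$ be a measure-preserving action on a $\sigma$-finite measure space $Z$, let $K$ be an odd kernel obeying \eqref{cz}, and consider
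\begin{equation}\label{limit}
\lim_{N\to\infty}\sum_{0<|h|\le N}e(P(h))K(h)f(\tau^hz).
\end{equation}
\begin{itemize}
\item[(a)] If $f\in L^1(Z)$ and $P\in\PP$, the limit exists for almost every $z$.
\item[(b)] If $f\in L^p(Z)$ with $1<p<\infty$, then for almost every $z$ the limit exists for all $P\in\PP$ simultaneously.
\end{itemize}
\end{corollary}

For $P=0$, part (a) is Cotlar's theorem \cite{cotlar}. For fixed $P$ and $p>1$, convergence follows from \cite{mst}. For Wiener--Wintner theorems such as (b) with linear phases, see \cite{lt}, \cite{osttw}.

Before giving the proofs we describe them informally. The operator $T_N$ is not of Calder\'on--Zygmund type, since its kernel oscillates in $y$. Tao \cite{tao} met the same obstacle for Fourier integral operators of critical order. He wrote the main part of the operator as $SA+E$, where $A$ is bounded on $L^1$, $S$ is a Calder\'on--Zygmund operator and $E$ is a harmless error. In effect, the Calder\'on--Zygmund decomposition is applied to $Af$ instead of $f$.

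This idea applies directly to \eqref{model} when $e(P(h))$ has period $b$. Apart from an error whose kernel is summable uniformly in $b$, the terms with $|h|\ge b$ then form a truncation of $SA$, where
\[
Af(x)=\frac1b\sum_{0\le a<b}e(P(a))f(x-a),\qquad Sf(x)=\sum_{l\ne0}\frac{f(x-bl)}{l}.
\]
A general polynomial, however, resembles different periodic functions at different scales, and no single average of this kind will serve.

Our factorization has the same form, but $A$ takes values in a larger space. The function $Af$ records, at each point $y$, both the mass $f(y)$ and the polynomial $P(\cdot,y)$. This map is an isometry on $\ell^1$. The other factor $S$ has a kernel which is smooth in $y$, so it is of weak-type $(1,1)$ once it is bounded on $\ell^2$. That modulations can be absorbed into a vector-valued kernel is known for the classical Carleson operator \cite{rrt}. Indeed, for quadratic $P$ the weak-type bound for the individual $T_N$ can be deduced from Carleson's theorem in this way.

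In \cite{tao} the $L^2$ bound for $S$ is classical. Here it is the main task, since it is dual to a strengthened form of Theorem \ref{carleson}. We prove it by adapting the scheme of Carleson's original paper \cite{carl}. Each part of the sum at which the local coefficients have size $\sigma$ is compared with one of $\sigma^{-O(1)}$ fixed frequencies. The exponent in this count turns out to be irrelevant. For that reason Weyl's inequality supplies all the arithmetic that is needed.

\section{Notation and preliminary reductions}\label{notation-sec}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $n$, $D$ and the Lebesgue exponents in use. The cardinality of a set $U$ is $|U|$, and $\langle f\rangle_U$ is the average of $f$ on $U$.

Dyadic cubes $J\subset\Z^n$ have side $\ell(J)=2^k$ with $k\ge0$. For an integer $\lambda\ge1$ we put
\[
J(\lambda):=\{y\in\Z^n:\dist(y,J)\le\lambda\ell(J)\},
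\]
which is a union of $(2\lambda+1)^n$ dyadic cubes of side $\ell(J)$. Let $\E_k$ be the operator which averages over dyadic cubes of side $2^k$, with $\E_k$ the identity for $k\le0$, and let $\Delta_k:=\E_{k-1}-\E_k$. The Hardy--Littlewood maximal operator is denoted by $\M$.

For a sequence of functions we write $\|(g_j)\|_{q,2}:=\|(\sum_j|g_j|^2)^{1/2}\|_q$. For a sequence of numbers we write
\[
\|(c_j)\|_V:=\sup_{i_0<\dots<i_l}\Big(\sum_{a=1}^l\Big|\sum_{i_{a-1}<j\le i_a}c_j\Big|^3\Big)^{1/3}.
\]
This norm dominates all partial sums, is at most $\sum_j|c_j|$, and does not increase when $j$ is restricted to an interval.

We use the following standard inequalities, in which $1<q<\infty$, $s\in\Z$, and the sequences are finite:
\begin{gather}
\|(\M g_j)\|_{q,2}\lesssim\|(g_j)\|_{q,2},\qquad \Big\|\sum_j\E_{j+s}|g_j|\Big\|_q\lesssim\Big\|\sum_j|g_j|\Big\|_q,\label{fs}\\
\|(d_j)\|_{q,2}\sim\Big\|\sum_jd_j\Big\|_q\sim\big\|\,\|(d_j)\|_V\big\|_q\qquad\text{if }d_j=\Delta_{j+s}d_j.\label{bl}
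\end{gather}
These are the Fefferman--Stein inequality, the dual of Doob's inequality, and the inequalities of Burkholder and L\'epingle; for the last see \cite{lep}, \cite{jsw}.

We also need Weyl's inequality in its inverse form. The following is the case of the circle, with equal side lengths, of \cite[Theorem 8.6]{gt}; see also \cite{sw}.

\begin{lemma}\label{weyl}
There is $C_0=C_0(n,D)$ with the following property. Let $0<\delta<1/2$ and $G(h)=\sum_{|\gamma|\le D}\beta_\gamma h^\gamma$, where $|\gamma|$ is the order of the multi-index $\gamma$. If $|\langle e(G)\rangle_{\{1,\dots,N\}^n}|\ge\delta$, then there is an integer $1\le b\le\delta^{-C_0}$ such that
\[
\dist(b\beta_\gamma,\Z)\le\delta^{-C_0}N^{-|\gamma|}\qquad\text{for all }\gamma\ne0.
\]
\end{lemma}

Call a sequence $(K_j)_{j\ge1}$ of functions on $\Z^n$ \emph{admissible} if $K_j$ is supported in $\{|h|\le2^j\}$ and
\[
\sum_hK_j(h)=0,\qquad |K_j(h)|\le2^{-jn},\qquad |K_j(h)-K_j(h')|\le2^{-j(n+1)}|h-h'|.
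\]
The reflected sequence $K_j(-h)$ is then admissible too. For any dyadic cube $R$ we have H\"ormander's condition
\begin{equation}\label{horm}
\sum_{y\notin R(1)}\sum_j\max_{x,x'\in R}|K_j(y-x)-K_j(y-x')|\lesssim1,
\end{equation}
because only the $j$ with $2^j>\ell(R)$ contribute, and each gives $O(2^{-j}\ell(R))$. Moreover
\begin{align}
|K_j*\Delta_kg|&\lesssim2^{k-j}\M\Delta_kg&&(k\le j),\label{fine}\\
\|K_j*\Delta_kg\|_2&\lesssim2^{-|j-k|/2}\|\Delta_kg\|_2&&(\text{all }k).\label{coarse}
\end{align}
The first bound follows from the Lipschitz estimate, and it gives the second when $k\le j$. If $k>j$, then $\Delta_kg$ is constant on each dyadic cube $J$ of side $2^{k-1}$. On $J$ the convolution is $O(\max_{J(1)}|\Delta_kg|)$, and it vanishes except within distance $2^j$ of the complement of $J$. This proves \eqref{coarse}.

Finally we decompose a kernel $K$ obeying \eqref{cz}, setting $K(0):=0$. Fix a Lipschitz function $\chi:\R^n\to[0,1]$ which is $1$ for $|x|\le1/2$ and $0$ for $|x|\ge1$, and let $\chi_j(h):=\chi(h/2^j)$. Put
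\[
H_j:=K\chi_j-\frac{\sum_hK(h)\chi_j(h)}{\sum_h\chi_j(h)}\,\chi_j,\qquad K_j:=H_j-H_{j-1}.
\]
The numerator is $O(1)$ by \eqref{cz}. Hence $H_0=0$, the sequence $(K_j)$ is a bounded multiple of an admissible one, and
\begin{equation}\label{trunc}
|K(h)1_{|h|\le N}-H_j(h)|\lesssim2^{-jn}1_{|h|\le2^{j+1}}\qquad\text{when }2^j\le N<2^{j+1}.
\end{equation}

\section{The factorization}\label{factor-sec}

Both theorems rest on the following estimate. Compared with Theorem \ref{carleson}, it allows an additional truncation which depends on the \emph{input} variable. This is what the supremum over $N$ in Theorem \ref{main} turns into under duality.

\begin{proposition}\label{C-est}
Let $(K_j)$ be admissible, let $j_*\ge1$, and let $t:\Z^n\to\{0,\dots,j_*\}$ be any function. For $j\in\Z$ write $u_j:=u1_{\{t\ge j\}}$, and define
\[
\CC u(y):=\sup_{Q\in\PP}\big\|\big(K_j*(e(Q)u_j)(y)\big)_{j\ge1}\big\|_V.
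\]
Then $\|\CC u\|_p\lesssim\|u\|_p$ for $1<p<\infty$, uniformly in $j_*$ and $t$.
\end{proposition}

For Theorem \ref{carleson}, take $t\equiv j_*$ and note that $h\mapsto Q(y-h)$ runs through $\PP$ as $Q$ does. By \eqref{trunc} the maximal function in that theorem, restricted to $N\le2^{j_*}$, is $O(\CC f+\M f)$. Now let $j_*\to\infty$.

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{C-est}]
By a limiting argument we may assume that $f$ is finitely supported and that the supremum is over $N\le2^{j_*}$. Let it be attained at $N(x)$, and put $t(x):=\lfloor\log_2N(x)\rfloor$ and $Tf(x):=T_{N(x)}f(x)$.

Let $X:=\ell^1(\PP)$, with $\PP$ regarded as a discrete set. For finitely supported $F:\Z^n\to X$ and scalar $f$, define
\[
Af(y):=f(y)\,\delta_{P(\cdot,y)},\qquad SF(x):=\sum_yH_{t(x)}(x-y)\sum_{Q\in\PP}F(y,Q)e(Q(x)).
\]
By \eqref{trunc} we have
\[
T=SA+E,\qquad |Ef|\lesssim\M f.
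\]
Thus $E$ is of weak-type $(1,1)$, and clearly $\|Af\|_{\ell^1(X)}=\|f\|_1$. It remains to show that $S$ maps $\ell^1(\Z^n;X)$ to weak $\ell^1$.

Since $H_{t(x)}=\sum_{1\le j\le t(x)}K_j$, we have
\[
\sum_xSF(x)u(x)=\sum_y\sum_QF(y,Q)\sum_{j\ge1}\sum_xK_j(x-y)e(Q(x))u_j(x).
\]
Proposition \ref{C-est} for the reflected kernels therefore gives $\|SF\|_2\lesssim\|F\|_{\ell^2(X)}$.

The rest is the vector-valued Calder\'on--Zygmund argument \cite{bcp}. Let $R$ run over the maximal dyadic cubes on which the average of $\|F\|_X$ exceeds $\alpha$. Let $G$ be obtained from $F$ by averaging over each $R$. Then $\|G\|_X\le2^n\alpha$, so
\[
\|SG\|_2^2\lesssim\alpha\|F\|_{\ell^1(X)},\qquad\sum_R|R(1)|\lesssim\alpha^{-1}\|F\|_{\ell^1(X)}.
\]
The functional $\nu\mapsto\sum_Q\nu(Q)e(Q(x))$ has norm one on $X$ and does not depend on $y$. Hence
\[
|S(F-G)(x)|\le\sum_R\|F1_R\|_{\ell^1(X)}\sum_j\max_{y,y'\in R}|K_j(x-y)-K_j(x-y')|.
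\]
By \eqref{horm}, the sum of this over $x\notin\bigcup_RR(1)$ is $O(\|F\|_{\ell^1(X)})$. Chebyshev's inequality finishes the proof.
\end{proof}

Note that when $F=Af$, the good function $G$ carries many polynomials at each point. It is not in the range of $A$, so this argument could not have been applied to $f$ itself.

The proof of Proposition \ref{C-est} is organized as follows. In Section \ref{select-sec} we make a short list of the frequencies at which $u$ has a large local average. In Section \ref{single-sec} we show that, for one fixed frequency, a run of scales with small averages contributes little. In Section \ref{C-sec} we split the scales into blocks so that these two facts can be combined.

\section{Selection of the large frequencies}\label{select-sec}

Fix $1<p<\infty$, a function $t$ as above, and a finitely supported $u$. Put $p_0:=\min(p,2)$ and $\theta:=(p_0-1)/2$.

We would like to use Bessel's inequality to count the polynomials $Q$ for which $e(Q)u$ has a large average on some cube. Polynomial phases are only weakly orthogonal. To compensate, we never allow more than $\Lambda$ selected cubes to overlap, and we select a new phase only when its correlation with the earlier ones is at most $1/\Lambda$.

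\begin{lemma}\label{select}
Let $0<\sigma\le1$, $s\in\Z$, and let $\Lambda\ge4$ be a perfect square. Call a pair $(J,Q)$, with $J$ dyadic of side $2^k$ and $Q\in\PP$, \emph{large} if $|\langle e(Q)u_{k-s}\rangle_J|>\sigma$. There are a finite collection $\mathcal T$ of pairs and a collection $\mathcal B$ of dyadic cubes with
\begin{equation}\label{count}
\Sigma:=\sum_{(I,Q')\in\mathcal T}|I|\lesssim\sigma^{-p}\Lambda^{1-\theta}\|u\|_p^p,\qquad\sum_{I\in\mathcal B}|I|\le\Sigma/\Lambda,
\end{equation}
such that every large pair $(J,Q)$ satisfies one of the following:
\begin{itemize}
\item[(i)] $J\subset I$ for some $I\in\mathcal B$;
\item[(ii)] $J\subset I$ and $|\langle e(Q-Q')\rangle_J|>1/\Lambda$ for some $(I,Q')\in\mathcal T$.
\end{itemize}
\end{lemma}

\begin{proof}
Only finitely many cubes occur in large pairs, and we visit them in order of decreasing size. At the cube $J$, call the pairs $(I,Q')$ already selected with $I\supset J$ the \emph{predecessors}. Suppose there are fewer than $\Lambda$ predecessors, and some large pair $(J,Q)$ has $|\langle e(Q-Q')\rangle_J|\le1/\Lambda$ for all of them. Then we select $(J,Q)$, and define its \emph{generation} to be one more than the number of its predecessors. We repeat this at $J$ for as long as possible, and then move on.

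Let $\mathcal T$ be the selected pairs and $\mathcal B$ the cubes of generation $\Lambda$. The alternative (i)--(ii) holds by construction. The selected pairs whose cubes contain a given point have generations $1,2,\dots$, in order of non-increasing size. So the cubes in $\mathcal B$ are disjoint and are covered $\Lambda$ times, which gives the second bound in \eqref{count}.

For the first bound, let $u':=u1_{\{|u|>\sigma/2\}}$. For $\pi=(I,Q')\in\mathcal T$ with $\ell(I)=2^{k_\pi}$, choose a unimodular multiple $\phi_\pi$ of $e(Q')1_I$ with
\[
\sum_xu'(x)1_{\{k_\pi\le t(x)+s\}}\phi_\pi(x)\ge\frac\sigma2|I|.
\]
At a given point $x$, the condition $k_\pi\le t(x)+s$ picks out the pairs from some generation onwards. Summing in $\pi$, we obtain
\begin{equation}\label{pairing}
\frac\sigma2\Sigma\le\sum_x|u'(x)|\Phi^*(x),\qquad\Phi^*:=\max_g\Big|\sum_{\pi\text{ of generation}\,\ge g}\phi_\pi\Big|.
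\end{equation}

Two selected cubes which meet are nested. Each pair $\pi=(I,Q')$ has fewer than $\Lambda$ predecessors, and the inner product of $\phi_\pi$ with each of theirs is at most $|I|/\Lambda$ in absolute value. So for every $\mathcal T'\subset\mathcal T$,
\begin{equation}\label{bessel}
\Big\|\sum_{\pi\in\mathcal T'}\phi_\pi\Big\|_2^2\le3\sum_{(I,Q')\in\mathcal T'}|I|.
\end{equation}
Divide the generations into $\Lambda^{1/2}$ consecutive groups of length $\Lambda^{1/2}$. Let $\Phi_i$ be the sum of the $\phi_\pi$ in the $i$th group, and $N_i\le\Lambda^{1/2}$ the sum of their absolute values. Then $\Phi^*\le\sum_i|\Phi_i|+\max_iN_i$. By Cauchy--Schwarz and \eqref{bessel},
\[
\|\Phi^*\|_2^2\lesssim\Lambda^{1/2}\sum_i\big(\|\Phi_i\|_2^2+\|N_i\|_1\big)\lesssim\Lambda^{1/2}\Sigma.
\]
Also $\Phi^*\le\Lambda$, so $\|\Phi^*\|_{p_0'}^{p_0'}\lesssim\Lambda^{p_0'-3/2}\Sigma$. H\"older's inequality in \eqref{pairing} now gives
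\[
\Sigma\lesssim\sigma^{-p_0}\Lambda^{1-\theta}\|u'\|_{p_0}^{p_0}\lesssim\sigma^{-p}\Lambda^{1-\theta}\|u\|_p^p.\qedhere
\]
\end{proof}

\section{The estimate for a single frequency}\label{single-sec}

There are no polynomials in this section. The guiding fact is that a bounded martingale accumulates only $O(\sigma)$ of quadratic variation while it is within $\sigma$ of the origin. A singular integral, summed over such scales, should therefore have size about $\sigma^{1/2}$.

We begin by comparing singular integrals with martingales, in the manner of \cite{jsw}. Throughout, $(K_j)$ is admissible.

\begin{lemma}\label{lp}
For $1<q<\infty$ and any finite sequence $(g_j)$ in $\ell^q$,
\[
\big\|\,\|(K_j*g_j)\|_V\big\|_q\lesssim\|(K_j*g_j)\|_{q,2}^{1/2}\,\|(g_j)\|_{q,2}^{1/2}\lesssim\|(g_j)\|_{q,2}.
\]
\end{lemma}

\begin{proof}
Write $K_j*g_j=\sum_{s\in\Z}\Delta_{j+s}(K_j*g_j)$. By \eqref{bl} the left-hand side is $O(\sum_sY_s)$, where $Y_s:=\|(\Delta_{j+s}(K_j*g_j))\|_{q,2}$. From \eqref{fs},
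\[
Y_s\lesssim\|(K_j*g_j)\|_{q,2}\lesssim\|(g_j)\|_{q,2}.
\]
For $q=2$ the adjoint of \eqref{coarse} gives $Y_s\lesssim2^{-|s|/2}\|(g_j)\|_{2,2}$. By interpolation, $Y_s\lesssim2^{-c|s|}\|(g_j)\|_{q,2}$ for some $c=c(q)>0$. Take the geometric mean of this with the first bound for $Y_s$, and sum in $s$.
\end{proof}

For the rest of this section, let $(w_j)_{j\ge0}$ be functions supported in a finite set $U$, vanishing for large $j$, and such that
\begin{equation}\label{bv}
\sum_{j\ge0}|w_j-w_{j+1}|\le1\quad\text{pointwise}.
\end{equation}
In particular $|w_j|\le1$. The next lemma is a discrete form of the It\^o--Tanaka bound for local time.

\begin{lemma}\label{local-time}
Let $s\in\Z$ and $\sigma>0$. For $j\ge1$ put $d_{j,s}:=\Delta_{j+s}w_j$, and let $d'_{j,s}$ be its restriction to the set where $|\E_{j+s}w_j|$ and $|\E_{j+s-1}w_j|$ are both at most $2\sigma$. Then
\begin{align}
\|(d_{j,s})_j\|_{q,2}&\lesssim|U|^{1/q}&&(1<q<\infty),\label{sq}\\
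\|(d'_{j,s})_j\|_{q,2}&\lesssim\sigma^{1/2}|U|^{1/q}&&(2<q<\infty).\label{sq-small}
\end{align}
\end{lemma}

\begin{proof}
We drop the subscript $s$. Put $a_j:=\E_{j+s}w_j$ and $v_j:=\E_{j+s-1}(w_{j-1}-w_j)$, so that
\[
a_{j-1}=a_j+d_j+v_j.
\]
By \eqref{fs} and \eqref{bv}, the function $Y:=|a_0|+\sum_j|v_j|$ obeys $\|Y\|_q\lesssim|U|^{1/q}$ for all $1<q<\infty$. Since $\sum_jd_j=a_0-\sum_jv_j$, we obtain \eqref{sq} from \eqref{bl}.

The function $\varphi(z):=(\sigma^2+|z|^2)^{1/2}-\sigma$ is convex and $1$-Lipschitz on the complex plane, and vanishes at $0$. On the disk $|z|\le2\sigma$ its Hessian is bounded below by a multiple of $\sigma^{-1}$. Thus, with $z_j:=a_j(\sigma^2+|a_j|^2)^{-1/2}$ and an absolute constant $c>0$,
\[
\varphi(a_{j-1})\ge\varphi(a_j)+\operatorname{Re}(\overline{z_j}d_j)+c\sigma^{-1}|d'_j|^2-|v_j|.
\]
Summing in $j$ yields
\[
c\sigma^{-1}\sum_j|d_j'|^2\le Y+\Big|\sum_j\overline{z_j}d_j\Big|.
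\]
The factor $z_j$ is bounded by $1$ and is constant on dyadic cubes of side $2^{j+s}$. So \eqref{bl} and \eqref{sq} apply, and the right-hand side has $\ell^{q/2}$ norm $O(|U|^{2/q})$. This is \eqref{sq-small}.
\end{proof}

\begin{proposition}\label{single}
Let $m,L\ge0$ be integers and $2<q<\infty$. There is a set $\Omega$ with
\begin{equation}\label{omega-size}
|\Omega|\lesssim\big((m+L+1)^q2^{-mq/4}+2^{(m-L)/2}\big)|U|
\end{equation}
which has the following property. Let $y\notin\Omega$, and let $\mathcal J$ be an interval of positive integers such that
\begin{equation}\label{hyp}
|\E_kw_j(x)|\le2^{1-m}\quad\text{whenever }j\in\mathcal J,\ \ j-m\le k\le j+L,\ \ |x-y|\le2^j.
\end{equation}
Then $\|(K_j*w_j(y))_{j\in\mathcal J}\|_V\le2^{-m/4}$.
\end{proposition}

\begin{proof}
Use the notation of Lemma \ref{local-time} with $\sigma=2^{-m}$, and put
\begin{gather*}
G_1:=\sum_{s\le-m}\|(K_j*d_{j,s})_j\|_V,\qquad G_2:=\sum_{-m<s\le L}\|(K_j*d'_{j,s})_j\|_V,\\
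G_3:=\sum_{s>L}\|(K_j*d_{j,s})_j\|_V.
\end{gather*}
We have $w_j=\sum_sd_{j,s}$. If \eqref{hyp} holds, then $K_j*d_{j,s}(y)=K_j*d'_{j,s}(y)$ for $j\in\mathcal J$ and $-m<s\le L$. The quantity to be estimated is then at most $G_1(y)+G_2(y)+G_3(y)$. So we may take $\Omega:=\{G_1+G_2+G_3>2^{-m/4}\}$.

We apply Lemma \ref{lp} to each of the three sums. For $G_1$ we combine it with \eqref{fine}, \eqref{fs} and \eqref{sq}; for $G_2$ with \eqref{sq-small}; and for $G_3$ with \eqref{coarse} and \eqref{sq}. This gives
\begin{gather*}
\|G_1\|_q\lesssim\sum_{s\le-m}2^{s/2}|U|^{1/q},\qquad\|G_2\|_q\lesssim(m+L)2^{-m/2}|U|^{1/q},\\
\|G_3\|_2\lesssim\sum_{s>L}2^{-s/4}|U|^{1/2}.
\end{gather*}
Now \eqref{omega-size} follows from Chebyshev's inequality.
\end{proof}

The threshold $2^{-m/4}$ does not depend on $q$ or $L$. By taking both large, we will be able to use this proposition for $2^{Cm}$ frequencies at once, whatever the value of $C$.

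\section{Boundedness of $\CC$}\label{C-sec}

We now prove Proposition \ref{C-est}. Fix $1<p<\infty$ and a finitely supported $u$. By homogeneity and Marcinkiewicz interpolation, it is enough to find a set of size $O(\|u\|_p^p)$ outside which $\CC u\lesssim1$.

\medskip\noindent\emph{Step 1: reduction to bounded functions.}
Let $\mathcal R$ be the collection of maximal dyadic cubes $R$ with $\langle|u|\rangle_R>2^{-n}$. Then $\sum_{\mathcal R}|R|\lesssim\|u\|_p^p$. Let $\E_{\mathcal R}$ replace a function by its average on each $R\in\mathcal R$ and leave it unchanged elsewhere. By maximality $\E_{\mathcal R}|u|\le1$. Hence for each $Q\in\PP$ the functions
\[
w_j^Q:=\E_{\mathcal R}(e(Q)u_j)
\]
obey \eqref{bv}, and they vanish for $j>j_*$. Uniformly in $Q$,
\[
\sum_j|K_j*(e(Q)u_j-w_j^Q)(y)|\le\sum_{R\in\mathcal R}|R|\sum_j\max_{x,x'\in R}|K_j(y-x)-K_j(y-x')|.
\]
Let $\Omega_0$ be the union of the sets $R(1)$ and the set where the right-hand side exceeds $1$. By \eqref{horm}, $|\Omega_0|\lesssim\|u\|_p^p$. It now suffices to show that
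\begin{equation}\label{goal}
\|(K_j*w_j^Q(y))_{j\ge1}\|_V\lesssim1\qquad\text{for all }Q\in\PP
\end{equation}
when $y$ lies outside $\Omega_0$ and a further set of size $O(\|u\|_p^p)$.

\medskip\noindent\emph{Step 2: the exceptional sets.}
We introduce positive integers $C_1,C_2,C_3,B$ depending only on $n,D,p$. The order in which they are chosen matters: $C_1$ and $C_2$ will not depend on $B$.

Choose $C_1$ with $2C_1\theta\ge p+n+1$. For $m\ge1$ and each $s$ with $-m\le s\le Bm$, apply Lemma \ref{select} with $\sigma=2^{-m}$ and $\Lambda=\Lambda_m:=4^{C_1m}$. This gives collections $\mathcal T_{m,s}$ and $\mathcal B_{m,s}$. Let $\Omega'_m$ be the union of the sets $I(2^m)$ over all $I\in\mathcal B_{m,s}$ and all these $s$. By \eqref{count},
\begin{equation}\label{omega1}
|\Omega'_m|\lesssim Bm\,2^{mn}2^{mp}\Lambda_m^{-\theta}\|u\|_p^p\le Bm\,2^{-m}\|u\|_p^p.
\end{equation}

Next let $\mathcal L_m$ consist of all pairs $(I',Q'+r)$ such that:
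\begin{itemize}
\item $(I,Q')\in\mathcal T_{m,s}$ for one of these $s$, and $I'\subset I(2^m)$ is a dyadic cube of side $\ell(I)$;
\item $r\in\PP$ has all its coefficients in $\{0,\frac1b,\dots,\frac{b-1}b\}$ for some $b\le\Lambda_m^{C_0}$.
\end{itemize}
By \eqref{count} there is $C_2$, independent of $B$, such that
\begin{equation}\label{list}
\sum_{(I',Q^*)\in\mathcal L_m}|I'|\lesssim Bm\,2^{C_2m}\|u\|_p^p.
\end{equation}

We now fix $B:=2C_2+3$ and $q:=4C_2+4$. For each $(I',Q^*)\in\mathcal L_m$, apply Proposition \ref{single} with $U=I'(1)$ and $w_j=1_Uw_j^{Q^*}$, with $m-1$ in place of $m$, and with $L=B(m-1)$. The resulting set has size $O(m^q2^{-(C_2+1)m}|I'|)$. Let $\Omega''_m$ be the union of these sets. By \eqref{list},
\begin{equation}\label{omega2}
|\Omega_m''|\lesssim m^{q+1}2^{-m}\|u\|_p^p.
\end{equation}

The bounds \eqref{omega1} and \eqref{omega2} are summable in $m$. From now on we fix a point $y$ outside $\Omega_0$ and all the sets $\Omega'_m$, $\Omega''_m$. We also fix $Q\in\PP$.

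\medskip\noindent\emph{Step 3: splitting the scales.}
For $m\ge0$, call a scale $j\ge1$ \emph{$m$-small} if
\[
|\E_kw_j^Q(x)|\le2^{-m}\qquad\text{whenever }j-m\le k\le j+Bm\text{ and }|x-y|\le2^j.
\]
Every scale is $0$-small, and scales $j>j_*$ are $m$-small for all $m$. If $j$ is $m$-small, then
\begin{equation}\label{one-scale}
|K_j*w_j^Q(y)|\lesssim2^{-m}.
\end{equation}
Indeed, $\E_{j-m}w_j^Q$ contributes $O(2^{-m})$ by definition. The remainder $w_j^Q-\E_{j-m}w_j^Q$ contributes $O(2^{-m})$ by the Lipschitz bound for $K_j$.

Let $j_m$ be the largest scale which fails to be $m'$-small for some $m'\le m$, or $0$ if there is none. Then $0=j_0\le j_1\le\dots\le j_*$. By \eqref{one-scale}, the scales above every $j_m$ contribute nothing to \eqref{goal}. It is therefore enough to prove, for each $m\ge1$, that
\begin{equation}\label{block}
\big\|(K_j*w_j^Q(y))_{j_{m-1}<j\le j_m}\big\|_V\lesssim2^{-m/4}.
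\end{equation}

All scales in this block are $(m-1)$-small. By \eqref{one-scale}, any $O(m)$ of them contribute only $O(m2^{-m})$. We may thus assume that $j_m>j_{m-1}$ and $j_m>m$. In particular, $j_m$ is not $m$-small.

\medskip\noindent\emph{Step 4: replacing $Q$ by a listed frequency.}
Since $j_m$ is not $m$-small, there is a dyadic cube $J$ of side $2^k$ with
\begin{equation}\label{J}
j_m-m\le k\le j_m+Bm,\qquad\dist(y,J)\le2^{j_m},
\end{equation}
and $|\langle w_{j_m}^Q\rangle_J|>2^{-m}$. If $J$ is strictly contained in some $R\in\mathcal R$, we replace it by $R$. This does not change the average. It also preserves \eqref{J}, because $y\notin R(1)$ forces $\ell(R)<\dist(y,R)\le2^{j_m}$. After this replacement,
\[
|\langle e(Q)u_{j_m}\rangle_J|=|\langle w_{j_m}^Q\rangle_J|>2^{-m}.
\]
So $(J,Q)$ is large in the sense of Lemma \ref{select}, with $s=k-j_m$.

By \eqref{J} we have $y\in J(2^m)$. Since $y\notin\Omega'_m$, alternative (i) of that lemma is impossible. Hence there is $(I,Q')\in\mathcal T_{m,s}$ with $J\subset I$ and $|\langle e(Q-Q')\rangle_J|>1/\Lambda_m$. Write $J=x_0+\{1,\dots,2^k\}^n$ and apply Lemma \ref{weyl}. On $\Z^n$ we obtain
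\[
e(Q)=e(Q'+r)\,e(\beta+W),\qquad W(x)=\sum_{0<|\gamma|\le D}\epsilon_\gamma(x-x_0)^\gamma,
\]
where $\beta\in\R$, $r$ is as in Step 2, and $|\epsilon_\gamma|\le\Lambda_m^{C_0}2^{-k|\gamma|}$.

Put $Q^*:=Q'+r$, and let $I'$ be the dyadic cube of side $\ell(I)$ which contains $y$. Then $(I',Q^*)\in\mathcal L_m$ and $\ell(I')\ge2^{j_m-m}$.

If $|x-y|\le2^{j_m}$, then $|x-x_0|\le3\cdot2^{k+m}$ by \eqref{J}, and so
\[
|\nabla W(x)|\lesssim\Lambda_m^{C_0}2^{mD}2^{-k}\le\Lambda_m^{C_0}2^{m(D+1)}2^{-j_m}.
\]
With $c:=e(\beta+W(y))$ and $C_3$ large enough, it follows that
\[
|e(Q(x))-c\,e(Q^*(x))|\le2^{C_3m-j_m}|x-y|\qquad\text{for }|x-y|\le2^{j_m}.
\]
If $x$ lies in a cube $R\in\mathcal R$, then $\ell(R)<|x-y|$, so all of $R$ is within $2|x-y|$ of $y$. As $\E_{\mathcal R}|u|\le1$, we conclude that for every $j$,
\begin{equation}\label{approx}
|w_j^Q(x)-c\,w_j^{Q^*}(x)|\le2^{C_3m+1-j_m}|x-y|\qquad\text{for }|x-y|\le2^{j_m-1}.
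\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Let $\mathcal J$ be the interval of scales
\[
j_{m-1}<j\le j_m-(B+C_3+2)m.
\]
This omits only $O(m)$ scales of the block, which are acceptable by Step 3. From \eqref{approx},
\[
\sum_{j\in\mathcal J}|K_j*(w_j^Q-c\,w_j^{Q^*})(y)|\lesssim\sum_{j\in\mathcal J}2^{C_3m+j-j_m}\lesssim2^{-m}.
\]
It remains to estimate $\|(K_j*w_j^{Q^*}(y))_{j\in\mathcal J}\|_V$.

Let $j\in\mathcal J$, $j-(m-1)\le k\le j+B(m-1)$ and $|x-y|\le2^j$. The value $\E_kw_j^{Q^*}(x)$ involves only points within distance $2^{j+Bm}$ of $y$. Since $2^{j+Bm}\le2^{j_m-m}\le\ell(I')$, these points lie in $U=I'(1)$, and \eqref{approx} applies to them. Because $j$ is $(m-1)$-small, we get
\[
|\E_k(1_Uw_j^{Q^*})(x)|\le2^{1-m}+2^{C_3m+1-j_m}2^{j+Bm}\le2^{2-m}.
\]
This is the hypothesis \eqref{hyp}, with the parameters used in Step 2. Moreover $K_j*w_j^{Q^*}(y)=K_j*(1_Uw_j^{Q^*})(y)$. As $y\notin\Omega''_m$, Proposition \ref{single} gives
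\[
\|(K_j*w_j^{Q^*}(y))_{j\in\mathcal J}\|_V\le2^{-(m-1)/4}.
\]
This proves \eqref{block}, hence Proposition \ref{C-est}, and with it Theorems \ref{main} and \ref{carleson}. \qed

\section{Almost everywhere convergence}\label{ergodic-sec}

We prove Corollary \ref{ergodic}, starting with (b). For a finitely supported kernel $H$ write
\[
H^Pf(z):=\sum_he(P(h))H(h)f(\tau^hz).
\]
Let $(K_j)$ be admissible. Apply Calder\'on's transference principle \cite{cald} to Proposition \ref{C-est} with $t\equiv j_*$, and let $j_*\to\infty$. This shows that $\sup_{P\in\PP}\|(K_j^Pf(z))_j\|_V$ belongs to $L^p(Z)$. (For finite $j_*$ the supremum may be restricted to rational coefficients, so it is measurable.) Hence, outside one null set, the series $\sum_jK_j^Pf(z)$ converges for every $P\in\PP$.

Let $\epsilon$ be the reciprocal of a positive integer, and let $\rho\in\{1,1+\epsilon,\dots,2-\epsilon\}$. Choose an even Lipschitz function $\psi$ with values in $[0,1]$, equal to $1$ for $|x|\le\rho$ and to $0$ for $|x|\ge\rho+\epsilon$. Put $H_{j,\rho,\epsilon}(h):=K(h)\psi(h/2^j)$. Since $K$ is odd, each of the sequences
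\[
(H_{j,\rho,\epsilon}-H_{j-1,\rho,\epsilon})_j,\qquad(H_{j,\rho,\epsilon}-H_{j,\rho',\epsilon'})_j
\]
is a constant multiple of an admissible sequence, after a shift of the index. There are only countably many of them. So outside one null set, and for all $P$, the limit $\lim_jH^P_{j,\rho,\epsilon}f(z)$ exists and does not depend on $\rho$ or $\epsilon$.

Given $\epsilon$ and $N\ge1$, choose $j$ and $\rho$ with $2^j\rho\le N\le2^j(\rho+\epsilon)$. The kernels $K1_{|h|\le N}$ and $H_{j,\rho,\epsilon}$ differ by $O(2^{-jn})$, on a shell containing $O((\epsilon+2^{-j})2^{jn})$ points. By H\"older's inequality, the sum in \eqref{limit} differs from $H_{j,\rho,\epsilon}^Pf(z)$ by at most
\[
C(\epsilon+2^{-j})^{1/p'}\sup_{N'\ge1}\Big((N')^{-n}\sum_{|h|\le N'}|f(\tau^hz)|^p\Big)^{1/p}.
\]
The supremum is finite almost everywhere, by the maximal ergodic theorem. Letting $N\to\infty$ and then $\epsilon\to0$ proves (b).

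For (a), transfer Theorem \ref{main} with the phase $P(x-y)$. This gives a weak-type $(1,1)$ bound on $Z$ for the supremum over $N$ of the sums in \eqref{limit}. By (b) these sums converge almost everywhere for $f$ in the dense class $L^1\cap L^2$. They therefore do so for all $f\in L^1$. \qed

\section{Remarks}\label{remarks-sec}

The variables $x$ and $y$ cannot be exchanged in the hypothesis of Theorem \ref{main}. Phases which are linear in $y$ and arbitrary in $x$ give linearizations of the Carleson operator, and Kolmogorov's example shows that these are not uniformly of weak-type $(1,1)$. In our argument the restriction $p>1$ in Proposition \ref{C-est} appears in Lemma \ref{select}, where the gain $\Lambda^{-\theta}$ vanishes at $p=1$.

The arithmetic of polynomials was used only in Step 4 of Section \ref{C-sec}. What we needed there is that a phase which correlates with a given one on a cube is close, at smaller scales and up to a constant factor, to one of polynomially many phases. It would be interesting to know whether nilsequences of bounded complexity can be handled in a similar way.

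We have not treated kernels $K(x,y)$ which are not of convolution type. Nor have we proved a weak-type $(1,1)$ bound for the variation of $T_Nf$ in $N$. By duality, the latter would call for a version of Lemma \ref{local-time} under a weaker hypothesis than \eqref{bv}.

\end{document}
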